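\documentclass[reqno,12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[The]{Definition}
\newtheorem{Result}{\textbf{Main Result}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title{The Mather quotient of polynomial magnetic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
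We prove that Mather's problem on the total disconnectedness of the quotient Aubry set has a negative answer for real-analytic Lagrangians, and even for trigonometric polynomials. Every finite-dimensional compact metric space embeds in the Mather quotient of a magnetic Hamiltonian $\frac12|p|^2+p\cdot X$ on a flat torus, with $X$ a trigonometric polynomial. Finite dimension is necessary. In the same class, Sard's theorem fails for weak KAM solutions, the Aubry set can be smaller than the chain recurrent set, and it is not upper semicontinuous along analytic one-parameter families. The proof uses a self-affine Whitney set, a recursive system of affine maps that tests membership in this set at all scales, and an exact realization of these maps as the monodromy of a Fuchsian equation.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies how large the family of weak KAM solutions of a magnetic system can be when its coefficients are as regular as possible, namely trigonometric polynomials on a flat torus.

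Let $(M,g)$ be a closed connected Riemannian manifold. A $1$-form $\omega$ and a potential $V$ define the magnetic Lagrangian $L(\theta,v)=\frac12g_\theta(v,v)-\omega_\theta(v)-V(\theta)$ and the equation
\begin{equation}\label{eq:HJ}
\tfrac12\|Du+\omega\|^2+V=c[L],
\end{equation}
where $c[L]$ is Ma\~n\'e's critical value. The viscosity solutions of \eqref{eq:HJ} are the weak KAM solutions. For a vector field $X$, the choice $\omega=g(X,\cdot)$ and $V=-\frac12\|X\|^2$ gives the Ma\~n\'e Lagrangian
\[
L_X(\theta,v)=\tfrac12\|v-X(\theta)\|^2,
\]
for which \eqref{eq:HJ} reads $\frac12\|Du\|^2+Du(X)=0$.

Cannarsa, Cheng, Hong and Wei \cite{CCHW} proved that the singularities of a solution of \eqref{eq:HJ} propagate globally along the generalized gradient flow. Here we consider the Aubry set, on which all solutions are differentiable and by which they are determined. For any Tonelli Lagrangian $L$, let $h_t(\theta,\theta')$ be the least action of a curve joining $\theta$ to $\theta'$ in time $t$, and put
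\begin{gather*}
h(\theta,\theta')=\liminf_{t\to\infty}\bigl(h_t(\theta,\theta')+c[L]t\bigr),\qquad \A=\{\theta:h(\theta,\theta)=0\},\\
\delta(\theta,\theta')=h(\theta,\theta')+h(\theta',\theta).
\end{gather*}
The function $\delta$ is a semidistance on the projected Aubry set $\A$. The associated metric space $\A_M$ is the \emph{Mather quotient} \cite{Mather93}, and its points are the \emph{static classes}. It measures the non-uniqueness in \eqref{eq:HJ}: the distance $\delta(\theta,\theta')$ is the largest increment, from $\theta$ to $\theta'$, of a difference of two solutions. Mather \cite{Mather04} posed the following problem (see also \cite{FFR}).
\begin{center}
\fbox{\begin{minipage}{0.88\linewidth}
\vspace{2mm}
\textit{If $L$ is of class $C^\infty$, must $\A_M$ be totally disconnected?}
\vspace{2mm}
\end{minipage}}
\end{center}

The answer is positive if $\dim M\le3$ \cite{Mather03,FFR} and for mechanical Lagrangians in the zero cohomology class \cite{Sorrentino,FFR}. It is also positive for the stationary and periodic parts of the Aubry set \cite{FFR}, for generic Lagrangians \cite{BC}, and for metrics of nonnegative Ricci curvature \cite{CW}. Smallness of $\A_M$ implies upper semicontinuity of the Aubry set \cite{Bernard}, and it appears as a hypothesis in recent work such as \cite{NYZ}. In the opposite direction, Burago, Ivanov and Kleiner \cite{BIK} and Mather \cite{Mather04} gave examples of finite smoothness, in a dimension that grows with the smoothness. This is the pattern of Sard's theorem and of Whitney's example \cite{Whitney}. It suggests that enough regularity should force a positive answer, above all for analytic or algebraic data, where cut-off functions are unavailable. We show that no regularity assumption does so.

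We call a vector field or a metric on $\T^n=\R^n/\Z^n$ \emph{polynomial} if its coefficients are trigonometric polynomials. Ma\~n\'e Lagrangians on $\T^n$ refer to the standard flat metric.

\begin{Result}
For every $r\ge1$ there is a polynomial vector field $X$ on some torus $\T^n$ such that the Mather quotient of $L_X$ contains a homeomorphic copy of $[0,1]^r$. Moreover, there is a weak KAM solution $u$ such that $Du=0$ on $\A$ and $u(\A)$ contains a nondegenerate interval.

Consequently, for a compact metric space $Y$ the following are equivalent:
\begin{enumerate}[\rm(a)]
\item $Y$ has finite topological dimension;
\item $Y$ embeds in the Mather quotient of a Tonelli Lagrangian on a closed manifold;
\item $Y$ embeds in the Mather quotient of $L_X$ for a polynomial vector field $X$.
\end{enumerate}
(See Theorem \ref{thm:main} and Corollary \ref{cor:universal}.)
\end{Result}

The proof has three steps.
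\begin{enumerate}[--]
\item We start from a self-affine copy $K\subset\R^d$ of the cube, whose cube coordinates vary by at most $C|x-x'|^{12/5}$ between two points $x,x'\in K$. A jump of size $\varepsilon$ costs an action of order $\varepsilon^2$. Since $12/5>2$, the cube cannot be crossed cheaply by small jumps along $K$.
\item We construct finitely many affine maps, with domains, which preserve a variable $x$ and can be iterated forever only if $x\in K$. They perform a recursive test of $x$ at all scales. No initial state avoids the test, and small errors defeat it only at comparably small scales.
\item We realize these maps as the monodromy of a Fuchsian equation driven by a horseshoe. Monodromy depends only on homotopy classes. It therefore remains exact when every other ingredient is replaced by a polynomial approximation. This takes the place of cut-off functions.
\end{enumerate}

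Several ideas are borrowed. The set $K$ is a self-affine version of the constructions of Whitney \cite{Whitney} and Assouad \cite{Assouad}. Inserting recursive calls into every long loop is Hooper's device for Turing machines \cite{Hooper}; see also \cite{COT}. Undoing a computation to recover the memory is due to Bennett \cite{Bennett}, and the affine representation of stacks follows Moore \cite{Moore}. The local solution of the Riemann--Hilbert problem goes back to Lappo-Danilevsky \cite{LD}.

The same phenomenon occurs for geodesic flows.

\begin{Result}
For every $r\ge1$ there are polynomial Riemannian metrics $g$ on some torus, of fixed degree and arbitrarily close to the flat metric, and a constant $1$-form $\omega$, such that the Mather quotient of $\frac12g(v,v)-\omega(v)$ contains a copy of $[0,1]^r$. (See Corollary \ref{cor:riem}.)
\end{Result}

Fathi asked whether the Aubry set of $L_X$ equals the chain recurrent set of $X$. This is true for smooth $X$ if $\dim M\le3$ \cite{FFR}. We settle the polynomial case of this question, and of the question of semicontinuity discussed in \cite{Mather04,Bernard}.

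\begin{Result}
There is a family $X_\tau$ of polynomial vector fields on a torus, of fixed degree and analytic in $\tau$ near $0$, with the following properties. The chain recurrent set of $X_0$ is strictly larger than $\A(L_{X_0})$, and the map $\tau\mapsto\A(L_{X_\tau})$ is not upper semicontinuous at $0$. (See Theorem \ref{thm:chain}.)
\end{Result}

Our tori have very large dimension. By \cite{FFR} the dimension of an analytic example must be at least four, and we do not determine its least value. We also do not describe the part of the quotient outside the embedded cube.

Section \ref{sec:pre} collects the tools. In Section \ref{sec:main} we construct the affine system (Subsection \ref{sec:discrete}), pass to polynomial vector fields and metrics (Subsections \ref{sec:magnetic} and \ref{sec:riem}), and prove Main Result 3 (Subsection \ref{sec:chain}).

\section{Preliminaries}\label{sec:pre}

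We use the following standard facts; see \cite{Fathi}, \cite{Mather93} and \cite{FFR}.

\begin{Pro}\label{pro:basic}
Let $X$ be a smooth vector field on a closed connected Riemannian manifold, and let $L=L_X$.
\begin{enumerate}[\rm(1)]
\item We have $c[L]=0$. The function $h$ is nonnegative and Lipschitz, and satisfies the triangle inequality. Each $h(\theta,\cdot)$ is a weak KAM solution.
\item If $\theta'$ is an $\omega$-limit point of $\theta$, or $\theta$ is an $\alpha$-limit point of $\theta'$, for the flow of $X$, then $h(\theta,\theta')=0$.
\item The set $\A$ is compact and invariant under this flow, and the closure of an orbit in $\A$ lies in one static class. Every weak KAM solution is differentiable on $\A$, with $Du=0$ there.
\item If $h(\theta,\theta')=0$, then $\theta$ is joined to $\theta'$ by $(\varepsilon,T)$-chains of the flow, for all $\varepsilon,T>0$.
\item We have $\delta(\theta,\theta')\le Cd(\theta,\theta')^2$ on $\A$. This holds for every Tonelli Lagrangian.
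\end{enumerate}
\end{Pro}

\begin{Lem}\label{lem:K}
For every $r\ge1$ there are a compact set $K\subset\{x\in\R^d:|x|\le1/2\}$, with $d=7r$, and a linear map $s:\R^d\to\R^r$ that sends $K$ homeomorphically onto $[0,1]^r$, such that
\begin{equation}\label{eq:whitney}
|s(x)-s(x')|\le C|x-x'|^{12/5},\qquad x,x'\in K.
\end{equation}
Moreover, there is $\kappa\ge1$ with the following property. For arbitrarily small $\lambda>0$ there is a finite family $(S_a)_{a\in I}$ of invertible affine maps of $\R^d$ such that
\[
K=\bigcup_{a\in I}S_a(K),\qquad \Lip S_a\le\lambda,\qquad \Lip S_a^{-1}\le\lambda^{-\kappa}.
\]
\end{Lem}

\begin{proof}
Let $\psi:\T\to\R^2$ run at unit speed around a square of perimeter $1$, with corners at the multiples of $1/4$. Then $\frac12d_\T(t,t')\le|\psi(t)-\psi(t')|\le d_\T(t,t')$. Put $N=2^{16}$, $\mu=N^{-5/4}$ and
\[
\Psi(t)=\bigl(\psi(t),\psi(Nt),\psi(N^2t)\bigr),\qquad F(t)=\sum_{k\ge0}\mu^k\Psi(N^{3k}t).
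\]
Let $0<\Delta=|t-t'|\le1/2$. Choose $k\ge0$ and $i\in\{0,1,2\}$ with $\beta=N^{3k+i}\Delta\in(\frac1{2N},\frac12]$, and consider the $i$-th planar component of $F(t)-F(t')$. The term of index $k$ has norm at least $\mu^k\beta/2$. The earlier terms add up to at most $\mu^k\beta/(\mu N^3-1)\le\mu^k\beta/8$. The later terms add up to at most $\mu^{k+1}\le\mu^k\beta/8$. Since $\Delta\le N^{-3k}$,
\[
|F(t)-F(t')|\ge\mu^k/(8N)\ge\Delta^{5/12}/(8N).
\]
Hence the graph of $F$ over $[0,1]$ satisfies \eqref{eq:whitney}, with $s$ the first coordinate.

For $0\le a<N^3$, the map $t\mapsto\Psi((a+t)/N^3)$ agrees on $[0,1]$ with an affine map $\Psi_a$ whose slope has norm at most $2/N$. The graph is the union of its images under the invertible affine contractions
\[
(t,w)\mapsto\bigl((a+t)/N^3,\ \Psi_a(t)+\mu w\bigr).
\]
Take the product of $r$ copies and apply a homothety. This gives $K$, and one family $(S_a)$ with some $\lambda<1$ and some $\kappa$. The family of its $j$-fold compositions has constants $\lambda^j$ and $\kappa$.
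\end{proof}

A sequence $\ba\in I^{\mathbb N}$ is a \emph{code} of the point $x(\ba)=\lim_kS_{a_1}\circ\dots\circ S_{a_k}(0)$. The map $\ba\mapsto x(\ba)$ is continuous and onto $K$.

\begin{Lem}\label{lem:fuchs}
Let $(g_e)_{e\in E}$ be a finite family of invertible affine maps of $\C^m$. There are distinct points $z_e\in\C\setminus\{0\}$, affine maps $V_e:\C^m\to\C^m$, and loops $c_e$ based at $0$ and avoiding these points, such that continuation of the solutions of
\begin{equation}\label{eq:fuchs}
\frac{d\xi}{dz}=\sum_{e\in E}\frac{V_e(\xi)}{z-z_e}
\end{equation}
along $c_e$ is the map $g_e$. If the $g_e$ depend analytically on a parameter $\tau$, then for $\tau$ near $0$ the same points and loops can be used, with $V_e$ analytic in $\tau$.
\end{Lem}

\begin{proof}
View the affine group $G$ as the group of invertible matrices of size $m+1$ with last row $(0,\dots,0,1)$. Its Lie algebra $\mathfrak g$ consists of the matrices with last row zero. Fix the points $z_e$, and loops $c'_e$ winding once around $z_e$ and zero times around the other points. The monodromy along $c'_e$ is holomorphic in $V=(V_e)\in\mathfrak g^E$ and equals $\mathrm{Id}+2\pi iV_e+O(|V|^2)$. So the monodromy map $\mathfrak g^E\to G^E$ is biholomorphic near $0$.

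Choose a branch of the logarithm near the spectrum of $g_e$, with $\log1=0$. The holomorphic functional calculus gives $\log g_e\in\mathfrak g$, analytic in $\tau$. For a large integer $j$ we can choose $V$ so that the monodromy along $c'_e$ is $\exp(j^{-1}\log g_e)$ for all $e$. Let $c_e$ be $c'_e$ traversed $j$ times.
\end{proof}

\begin{defn}
An \emph{affine system} on $\R^m$ is a finite set $E$ of \emph{instructions}. Each $e\in E$ has an invertible affine map $g_e$, a compact set $P_e$ and an open set $P'_e\supset P_e$.

An \emph{orbit} is a sequence $(e_t,\eta_t)_{t\in\Z}$ with $\eta_t\in P_{e_t}$ and $\eta_{t+1}=g_{e_t}\eta_t$. The set $\mathcal O$ of orbits is compact in the product topology and invariant under the shift.

A \emph{pseudo-orbit of length $T$} consists of instructions $e_0,\dots,e_{T-1}$ and states $\eta_0,\dots,\eta_T$, with $\eta_t\in P'_{e_t}$ for $t<T$. Its \emph{errors} are the numbers $|\eta_{t+1}-g_{e_t}\eta_t|$. Its \emph{cost} is the sum of their squares.
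\end{defn}

\section{Large Mather quotients}\label{sec:main}

Fix $r$, and let $K$, $s$ and $\kappa$ be given by Lemma \ref{lem:K}. Choose an integer $b\ge96(\kappa+1)$ and put $D=8^{50b^2(b+2)}$. Then choose the family $(S_a)_{a\in I}$ with $\lambda\le D^{-2}$, and put $\nu=\lambda^{\kappa+1}$.

\subsection{Discrete case}\label{sec:discrete}

We first describe the instructions by their action on words. Let
\[
\Sigma=\{\circ,\#,q_1,q_2,q_3,q_4\}\sqcup I.
\]
An instruction acts on a triple $(A,B,Q)$ of finite or infinite words over $\Sigma$, and on a pair $(x,y)\in\R^d\times\R^d$. It never changes $x$. There are three kinds.

The \emph{moves} are the following, where $a\in I$:
\[
\begin{array}{lll}
\m_1:&(\circ^bA,\,B,\,q_1Q)\mapsto(A,\,\circ B,\,q_1Q),&y\mapsto x+\nu(y-x),\\[1mm]
\m_2^a:&(A,\,\circ B,\,q_2Q)\mapsto(\circ^bA,\,B,\,q_2aQ),&y\mapsto S_a^{-1}y,\\[1mm]
\m_3^a:&(\circ^bA,\,B,\,q_3aQ)\mapsto(A,\,\circ B,\,q_3Q),&y\mapsto S_ay,\\[1mm]
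\m_4:&(A,\,\circ B,\,q_4Q)\mapsto(\circ^bA,\,B,\,q_4Q),&y\mapsto x+\nu^{-1}(y-x).
\end{array}
\]
Every move ends, within the same instruction, with the \emph{opening}
\[
(A,B,Q)\mapsto(B,\#A,q_1Q).
\]

The \emph{turns} change only the first letter of $Q$. They replace $q_1$ by $q_2$, or $q_3$ by $q_4$, provided $A$ begins with $\circ^j\#$ for some $0\le j<b$. They replace $q_2$ by $q_3$ provided $B$ begins with $\#$.

The \emph{return} is
\begin{equation}\label{eq:return}
(A,\#B,q_4Q)\mapsto(B,A,Q),\quad\text{provided $A$ begins with $\circ$ or $B$ begins with $\circ^b$.}
\end{equation}
Turns and returns do not change $y$. Each alternative in these provisos counts as a separate instruction. Thus an instruction requires three prescribed prefixes, of length at most $b+1$. It replaces them by other words and possibly exchanges the first two words. A \emph{run} is a sequence of instructions that can be applied successively to some triple of words.

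We now turn this into an affine system. Give $\R^\Sigma$ the maximum norm, with open balls $\B_\varrho$ centered at $0$. For $\sigma\in\Sigma$, let $\phi_\sigma(v)=\mathbf 1_\sigma+v/8$, where $\mathbf 1_\sigma$ is a basis vector. For a finite word $\alpha$, let $\phi_\alpha=\phi_{\alpha_1}\circ\phi_{\alpha_2}\circ\cdots$. The sets $\phi_\sigma(\B_3)$ are disjoint subsets of $\B_3$. So each $v\in\B_3$ has an \emph{address}: the longest finite or infinite word all of whose finite prefixes $\alpha$ satisfy $v\in\phi_\alpha(\B_3)$. The address of $\phi_\alpha(v)$ is $\alpha$ followed by the address of $v$. Each infinite word is the address of exactly one vector, which has norm at most $8/7$, and we identify the two.

The state space is $\R^m=(\R^d)^2\times(\R^\Sigma)^3$, with the maximum of the five norms. A state consists of $x$, $y$ and three \emph{stack vectors}. Replacing a prefix $\alpha$ by $\alpha'$ corresponds to the map $\phi_{\alpha'}\circ\phi_\alpha^{-1}$. This defines the invertible affine maps $g_e$. If $e$ requires the prefixes $\alpha^1,\alpha^2,\alpha^3$, we put
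\[
P_e=\{|x|,|y|\le1\}\times\prod_{i=1}^3\phi_{\alpha^i}(\overline{\B}_{3/2}),\qquad
P'_e=\{|x|,|y|<2\}\times\prod_{i=1}^3\phi_{\alpha^i}(\B_2).
\]

Let $\ell(A)\in\{0,1,\dots,\infty\}$ be the number of letters $\circ$ at the beginning of $A$. We say that a move \emph{opens a call}. The \emph{budget} of the call is the value of $\ell$ on the first word just after the opening. Moves and returns are matched like brackets. The call consists of the instructions that follow the move, up to and including the matching return, which \emph{closes} it. The \emph{weight} of a finite run is the number of its moves and returns that do not belong to a call opened and closed during the run.

\begin{Lem}\label{lem:call}
Consider a call of budget $n<\infty$, and let $k=\lfloor n/b\rfloor$. Unless the run ends earlier, the call performs
\begin{equation}\label{eq:call}
\underbrace{\m_1\cdots\m_1}_{k},\ \text{turn},\ \m_2^{a_1}\cdots\m_2^{a_k},\ \text{turn},\ \m_3^{a_k}\cdots\m_3^{a_1},\ \text{turn},\ \underbrace{\m_4\cdots\m_4}_{k},\ \text{return},
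\end{equation}
for some $a_1,\dots,a_k\in I$, with a closed call of budget at most $k$ inserted after each move. The opening followed by the call acts as the identity, both on words and on $\R^m$. The length of the call is $e^{o(n)}$, and each of its proper initial segments has weight at most $8n/b$.
\end{Lem}

\begin{proof}
We use induction on $n$. At the start, $\ell(A)=n$, the word $B$ begins with $\#$, and $Q$ begins with $q_1$. As long as $\ell(A)\ge b$, only $\m_1$ is applicable. Its successive applications open calls of budgets $1,\dots,k$, which are smaller than $n$. By induction, each of these calls cancels its opening. In the second phase, $\ell(B)$ decreases from $k$ to $0$ and the letters $a_1,\dots,a_k$ are stored in $Q$. The third phase has again $k$ moves and must remove these letters in reverse order. So it undoes the second phase, and the fourth phase undoes the first. The return then undoes the opening.

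The length $N(n)$ and the maximal weight $w(n)$ of a proper initial segment, for budgets at most $n$, satisfy
\[
N(n)\le4+4k\bigl(1+N(k)\bigr),\qquad w(n)\le4k+w(k),
\]
with $N(n)=4$ and $w(n)=0$ for $n<b$. Hence $\log N(n)=O(\log^2(n+2))$ and $w(n)\le8n/b$.
\end{proof}

The next lemma says that calls of every budget are unavoidable, whatever the initial words are.

\begin{Lem}\label{lem:unavoidable}
Let $n\ge1$. A finite run in which no call of budget $n$ is opened and closed has weight at most $25bn$ and length $e^{o(n)}$, uniformly in the initial words.
\end{Lem}

\begin{proof}
Put $n'=bn$, and say that a call is \emph{large} if its budget is at least $n'$. Consider the run up to and including the first move that opens a large call, or the whole run if there is no such move. Delete from it the calls that it opens, together with the openings. Lemma \ref{lem:call} applies to these calls. What remains is cut by its returns into stages $0,\dots,J$.

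Within a stage the first letter of $Q$ advances through $q_1,\dots,q_4$, so there are at most four phases. The quantity $\ell(A)+b\,\ell(B)$ is constant in a stage. In each phase $\ell(B)$ is strictly monotone, and its value after a move is the budget of the call opened by that move. So a stage has at most $4n'$ moves, apart from the one that opens a large call.

Let $i_j$ be the value of $\ell(B)$ at the beginning of stage $j$, and let $j<J$. Since $\ell(B)=0$ at the return, $i_{j+1}$ is the constant value of $\ell(A)+b\,\ell(B)$ in stage $j$. Therefore $i_{j+1}\ge b\,i_j$, and stage $j$ has at most $4i_{j+1}/b$ moves. The proviso in \eqref{eq:return} gives $i_{j+1}\ge b$ when $j\ge1$. Also $i_j\le n'$, since otherwise stage $j$ would contain a move, and its first move would open a large call. It follows that
\[
J\le2+\log_bn',\qquad \sum_{j<J}i_j\le2n'.
\]
So all the stages together contain at most $8n'+1+8n'/b$ moves.

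If a large call is opened, its first $n$ moves open calls of budgets $1,\dots,n$. The run must end before the last of these is closed. An unfinished call of budget less than $n'$ adds at most $8n'/b$ to the weight. The weight is thus at most
\[
8n'+1+16n'/b+J+n\le25n'.
\]
We have counted $O(n')$ moves, turns and returns, and each move is followed by at most $N(n')$ other instructions. This bounds the length.
\end{proof}

We write $x_t$ for the $x$-component of the state $\eta_t$.

\begin{Pro}\label{pro:test}
For all sufficiently large $T$, every pseudo-orbit of length $T$ whose errors are at most $T^{-6}$ satisfies $\dist(x_0,K)\le T^{-5}$.
\end{Pro}

\begin{proof}
Choose $k$ with $\lambda^k\le T^{-6}<\lambda^{k-1}$, and put $n=bk$. Since $k=O(\log T)$, the bound on the length in Lemma \ref{lem:unavoidable} is less than some $T_1=T^{o(1)}$.

\emph{Step 1: the instructions form a run until a call of budget $n$ is closed.}
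Let $v_t$ be the triple of stack vectors of $\eta_t$. Let $\hat v_t$ be the exact image of $v_0$ under the instructions $e_0,\dots,e_{t-1}$. Suppose that these instructions form a run from the addresses of $v_0$ to those of $\hat v_t$, and that no call of budget $n$ has been opened and closed. Then $t<T_1$.

Closed calls cancel their openings, and turns have trivial linear part. On the stack vectors, the linear part of a return or of a move (with or without its opening) has norm at most $8^{b+2}$, and so does its inverse. By Lemma \ref{lem:unavoidable}, the linear part of the composition between any two times in $[0,t]$ has norm at most
\[
8^{2(b+2)\cdot25bn}=D^k\le\lambda^{-k/2}.
\]
Hence, for large $T$,
\[
|\hat v_t-v_t|\le T_1T^{-6}\lambda^{-k/2}\le T^{-3+o(1)}<8^{-b-1}.
\]
Since $\eta_t\in P'_{e_t}$, it follows that $\hat v_t$ satisfies the stack conditions of $e_t$ with $\B_3$ in place of $\B_2$. So $e_t$ is applicable to the addresses of $\hat v_t$ and produces those of $\hat v_{t+1}$. By induction and Lemma \ref{lem:unavoidable}, a call of budget $n$ is opened and closed by time $T_1$.

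\emph{Step 2: this call tests $x_0$.}
Up to time $T_1$ we have $|x_t-x_0|\le T_1T^{-6}$. If we replace $x_t$ by $x_0$ in the maps acting on $y$, the errors in $y$ are still at most $T^{-6+o(1)}$.

The call has the form \eqref{eq:call}, and the calls inserted in it have budget at most $k$. Each inserted call acts as the identity on $y$. By the weight bound in Lemma \ref{lem:call}, an error made during it is multiplied, by the time it closes, by at most $\nu^{-8k/b}\le\lambda^{-k/12}$. So each move of \eqref{eq:call}, together with the call that follows it, acts on $y$ as prescribed up to an error
\[
\varepsilon\le T^{-6+o(1)}\lambda^{-k/12}\le T^{-11/2+o(1)}.
\]
Let $y'$ and $y''$ be the values of $y$ at the first and second turns. The first phase gives $|y'-x_0|\le4\nu^k+C\varepsilon$. The second phase, read backwards, applies the contractions $S_{a_j}$. It gives
\[
|y'-S_{a_1}\circ\dots\circ S_{a_k}(y'')|\le C\varepsilon.
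\]
As $|y''|<2$, the point $S_{a_1}\circ\dots\circ S_{a_k}(y'')$ lies within $3\lambda^k$ of $K$. Therefore $\dist(x_0,K)\le C(\lambda^k+\varepsilon)\le T^{-5}$.
\end{proof}

\begin{Pro}\label{pro:drift}
There are $a_1,C>0$ such that every pseudo-orbit, of any length $T$ and of cost $a\le a_1$, satisfies
\[
|s(x_T)-s(x_0)|\le Ca^{5/12}.
\]
\end{Pro}

\begin{proof}
We cut the pseudo-orbit into blocks. Starting from $t_0=0$, let $T_j\ge1$ be the least integer such that the segment $[t_j,t_j+T_j]$ has cost $c_j>T_j^{-12}$, and put $t_{j+1}=t_j+T_j$. We stop when no such integer exists within the pseudo-orbit. Since $c_j\le a_1$, all the $T_j$ are large if $a_1$ is small.

The first $T_j-1$ errors of block $j$ are at most $(T_j-1)^{-6}$. By Proposition \ref{pro:test}, there is $x^{(j)}\in K$ with
\[
|x_{t_j}-x^{(j)}|\le(T_j-1)^{-5}\le Cc_j^{5/12}.
\]
The variable $x$ changes only through errors, so
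\[
|x_{t_{j+1}}-x_{t_j}|\le(T_j-1)^{-5}+c_j^{1/2}\le Cc_j^{5/12}.
\]
For two consecutive blocks, \eqref{eq:whitney} now gives $|s(x^{(j+1)})-s(x^{(j)})|\le C(c_j+c_{j+1})$. The sum of these terms is at most $Ca$.

If a segment of length $T'\ge1$ is left over at the end, its cost satisfies $c'\le T'^{-12}$. Along it $x$ changes by at most $(T'c')^{1/2}\le a^{5/12}$. The first and last blocks contribute at most $Ca^{5/12}$ more.
\end{proof}

It remains to produce orbits over $K$. Given a code $\ba$, we call a call \emph{standard} if it, and every call inside it, uses an initial segment of $\ba$ in \eqref{eq:call}. To be definite, a standard call uses the first alternative of \eqref{eq:return} if it was opened by $\m_1$ or $\m_3^a$, and the second one otherwise. That alternative always holds. Let $C_i(\ba)$ be the sequence of instructions of the standard call of budget $i$ opened by $\m_1$, and let $W_i(\ba)=C_i(\ba)\m_1$. Define the states
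\[
\xi_i(x)=(x,\ x,\ \circ^i\#\circ^\infty,\ \#\circ^\infty,\ q_1^\infty),\qquad 1\le i\le\infty,
\]
where the first word is $\circ^\infty$ if $i=\infty$. Then $\xi_i(x)\to\xi_\infty(x)$, and $\m_1$ sends $\xi_\infty(x)$ to $\xi_1(x)$.

\begin{Lem}\label{lem:orbits}
\hfill
\begin{enumerate}[\rm(1)]
\item If $|x-x(\ba)|\le\lambda^{\kappa i}/4$, then $W_i(\ba)$ leads from $\xi_i(x)$ to $\xi_{i+1}(x)$. Each instruction $e$ along the way is applied to a state in $P_e$.
\item As $i\to\infty$, the beginnings of $W_i(\ba)$ converge to $\be^+(\ba)=\m_1W_1(\ba)W_2(\ba)\cdots$, and the ends converge to a left-infinite sequence $\be^-(\ba)$. There is an orbit $o(\ba)$ with instructions $\be^-(\ba).\be^+(\ba)$ and state $\xi_\infty(x(\ba))$ at time $0$. It depends continuously on $\ba$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) By Lemma \ref{lem:call}, $C_i(\ba)$ leads to the words $(\circ^\infty,\circ^i\#\circ^\infty,q_1^\infty)$, with $y=x$. Then $\m_1$ gives $\xi_{i+1}(x)$. The stack conditions hold because all stack vectors represent infinite words.

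We check that $|y|\le1$ throughout. Suppose that a standard call with $1\le k\le i$ moves per phase starts with $|y|\le1$. In the first phase, $y$ is a convex combination of its initial value and $x$. After $j\le k$ moves of the second phase, its distance to the point $S_{a_j}^{-1}\circ\dots\circ S_{a_1}^{-1}x(\ba)\in K$ is at most
\[
\lambda^{-\kappa j}\bigl(2\nu^k+\lambda^{\kappa i}/4\bigr)\le2\lambda+1/4\le1/2.
\]
The last two phases retrace the same values. So the inserted calls also start with $|y|\le1$, and we conclude by induction.

(2) A call of large budget begins with moves $\m_1$ followed by calls of budgets $1,2,\dots$. It ends with moves $\m_4$ followed by calls of budgets $\dots,2,1,0$, and then the return. This gives both limits. Each finite part of them depends on finitely many letters of $\ba$. The conditions $\eta_t\in P_{e_t}$ pass to the limit from (1), because the $P_e$ are closed and the $g_e$ are invertible.
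\end{proof}

\subsection{Magnetic case}\label{sec:magnetic}

The next result applies to any affine system.

\begin{Pro}\label{pro:realize}
Given an affine system on $\R^m$, there are a polynomial vector field $X$ on $\T^{2m+4}$, a continuous map $\Theta:\mathcal O\to\T^{2m+4}$ and constants $a_0,C>0$ with the following properties.
\begin{enumerate}[\rm(1)]
\item The flow of $X$ takes $\Theta(o)$ to the image of the shifted orbit, in a time between $1/C$ and $C$.
\item Let $o=(e_t,\eta_t)$ and $o'=(e'_t,\eta'_t)$ be orbits. Suppose that a curve of duration at least $C$ joins $\Theta(o)$ to $\Theta(o')$ and has $L_X$-action $a<a_0$. Then there is a pseudo-orbit from $\eta_0$ to $\eta'_0$, with first instruction $e_0$ and cost at most $Ca$.
\item Consider a family of periodic orbits with the same period and instructions, whose states $\eta_0$ fill a compact convex set. On this family $\Theta$ is a Lipschitz function of $\eta_0$.
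\end{enumerate}
Suppose that the $g_e$ depend analytically on $\tau$. Then, for $\tau$ near $0$, the fields $X_\tau$ can be chosen of fixed degree and analytic in $\tau$, with {\rm(1)} and {\rm(3)} valid for every $\tau$ and {\rm(2)} for $\tau=0$. If $o$ is an orbit for all $\tau$, then $\Theta_\tau(o)\to\Theta_0(o)$ as $\tau\to0$.
\end{Pro}

\begin{proof}
\emph{Step 1: a polynomial system with the exact return maps.}
Horseshoes occur for time-one maps of smooth time-periodic vector fields on $\T^2$, and they persist under $C^1$ perturbations \cite{KH}. So there is a polynomial time-periodic field $Y(t,w)$ on $\T^2$ whose time-one map $f$ has a compact invariant set $\Lambda$ conjugate to the full shift on $E^\Z$. Let $w(\be)\in\Lambda$ be the point with itinerary $\be$, and let $\Lambda_e=\{w(\be):e_0=e\}$. Let $\hat\Lambda\subset\T^3$ be the union of the trajectories of $\partial_t+Y$ through $\{0\}\times\Lambda$.

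Extend the $g_e$ to $\C^m$ and apply Lemma \ref{lem:fuchs}, with the loops parametrized by $[0,1]$. Let $\varrho>0$ be smaller than the distance from the loops to the poles. Define $Z_0:\hat\Lambda\to\C$ to be $c_e(t)$ at time $t\in[0,1]$ on each trajectory starting in $\Lambda_e$. This function is continuous. Choose a complex trigonometric polynomial $Z$ on $\T^3$ with $|Z-Z_0|<\varrho$ on $\hat\Lambda$. Away from the sets $\{Z=z_e\}$, define a vector field $\hat X$ on $\T^3\times\C^m$ by
\[
\dot t=1,\qquad\dot w=Y(t,w),\qquad\dot\xi=\bigl((\partial_t+Y)Z\bigr)\sum_{e\in E}\frac{V_e(\xi)}{Z-z_e}.
\]
Thus $\xi$ is continued by \eqref{eq:fuchs} along the path traced by $Z$.

For $|z|<\varrho$, let $G_z$ be the continuation map of \eqref{eq:fuchs} along the segment from $0$ to $z$. On the section $\{t=0\}$, for $w$ near $\Lambda$, use the coordinates $(w,\eta)$ defined by $\xi=G_{Z(0,w)}\eta$. The sets $\Lambda_e$ have disjoint open neighborhoods $O_e$ such that, for $w\in O_e$, the path traced by $Z$ in unit time stays within $\varrho$ of $c_e$. Closed up by two segments, this path is homotopic to $c_e$. Hence the time-one map of $\hat X$ is exactly
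\begin{equation}\label{eq:exact}
(w,\eta)\mapsto(f(w),g_e\eta),\qquad w\in O_e.
\end{equation}

Write the $2m$ real coordinates of $\xi$ as $\tan\pi\vartheta_j$, with $\vartheta_j\in\T\setminus\{1/2\}$, and put
\[
\rho=\prod_{e\in E}|Z-z_e|^2\prod_{j=1}^{2m}\cos^2\pi\vartheta_j.
\]
Since $V_e$ is affine and $2\cos^2\pi\vartheta\,\tan\pi\vartheta=\sin2\pi\vartheta$, the field $X'=\rho\hat X$ extends to a polynomial vector field on $M'=\T^{2m+3}$.

To an orbit $o=(e_t,\eta_t)$ we associate the point $(w(\be),\eta_0)$ of the section. By \eqref{eq:exact}, the trajectories of these points form a compact invariant set $\Gamma\subset\{\rho>0\}$. Choose open neighborhoods $\Omega_0\Subset\Omega_1\Subset\Omega\Subset\{\rho>0\}$ of $\Gamma$. We take them so small that every point of $\overline\Omega\cap\{t=0\}$ satisfies $w\in O_e$ and $\operatorname{Re}\eta\in P'_e$ for some $e$.

\emph{Step 2: confinement.}
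A curve with $L_{X'}$-action at most $1$ needs a time at least $t_*>0$ to travel between $\overline\Omega_1$ and $M'\setminus\Omega$. Here $t_*$ depends only on these sets and on $\max|X'|$. Fix $R>1$ with $Rt_*-\sqrt{2t_*}>1$. We add a coordinate $\zeta\in\T$ and put $X=X'+\chi\,\partial_\zeta$, where $\chi$ is a trigonometric polynomial on $M'\times\T$ such that:
\begin{enumerate}[\rm(i)]
\item $\partial_\zeta\chi<-1$ on $\overline\Omega_0\times[0.1,0.3]$, and $\chi(\cdot,0.1)>0>\chi(\cdot,0.3)$ on $\overline\Omega_0$;
\item $\chi>1$ for $\zeta\in[0,0.05]\cup[0.4,0.5]$, and $\chi<-1$ for $\zeta\in[0.6,0.7]$;
\item $\chi>R$ on $(M'\setminus\Omega_1)\times[0,0.5]$.
\end{enumerate}
A smooth function with these properties exists. They are open in the $C^1$ topology, so a trigonometric polynomial exists as well.

By (i), over each complete trajectory in $\Omega_0$ there is exactly one solution $\zeta$ that stays in $[0.1,0.3]$ for all time. It differs by at most $e^{-T}$ from any solution started in this interval $T$ units of time earlier. So it depends continuously on the trajectory. This defines $\Theta$ and proves (1). Over a periodic trajectory, the value of $\zeta$ is the fixed point of a contraction that depends smoothly on $\eta_0$. This gives (3).

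Let $\gamma$ be a curve as in (2), with $a_0\le1/10$. Wherever $\dot\zeta$ and $\chi$ have opposite signs and $|\chi|\ge1$, we have $\frac12(\dot\zeta-\chi)^2\ge2|\dot\zeta|$. So crossing one of the three strips in (ii) against the sign of $\chi$ costs at least $1/10$. The coordinate $\zeta$ therefore cannot leave $(0,0.5)$ downwards. If it leaves upwards, it cannot come back to $[0.1,0.3]$ from either side. Hence $\zeta$ stays in $(0,0.5)$.

Let $\gamma'$ be the projection of $\gamma$ to $M'$. If $\gamma'$ left $\Omega$, it would stay outside $\Omega_1$ during a time interval of length $t_*$. By (iii), $\zeta$ would increase by at least $Rt_*-\sqrt{2t_*}>1$ on that interval. So $\gamma'$ stays in $\Omega$.

\emph{Step 3: the pseudo-orbit.}
On $\Omega$ the function $\rho$ lies between two positive constants. After the change of time with derivative $\rho(\gamma')$, we have
\[
\int|\dot\gamma'-\hat X(\gamma')|^2\le Ca.
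\]
If $a_0$ is small and the duration is large, the lifted coordinate $t$ increases along $\gamma'$ by a positive integer $T$. Cut $\gamma'$ at times when this coordinate equals $0,1,\dots,T$, the first and last being the endpoints. Let $\varepsilon_j^2$ be the above integral over the $j$-th piece. The duration of that piece is $1+O(\varepsilon_j)$. By Gronwall's inequality, its final point is within $C\varepsilon_j$ of the time-one image of its initial point.

Each cutting point lies in $\Omega\cap\{t=0\}$, so it determines an instruction $e$ and a state $\operatorname{Re}\eta\in P'_e$. The maps $g_e$ are real. By \eqref{eq:exact}, these instructions and states form a pseudo-orbit with errors at most $C\varepsilon_j$. This proves (2).

Finally, in the presence of $\tau$ only the maps $V_e$ vary. We keep $Y$, $Z$ and $\chi$ as for $\tau=0$. Limits of orbits as $\tau\to0$ are orbits for $\tau=0$. So $\Gamma$ stays in $\Omega_0$ for small $\tau$, and the remaining assertions follow from (i) as before.
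\end{proof}

\begin{The}\label{thm:main}
Let $X$ be the polynomial vector field given by Proposition \ref{pro:realize} for the system of Subsection \ref{sec:discrete}. The Mather quotient of $L_X$ contains a homeomorphic copy of $[0,1]^r$. There is a weak KAM solution $u$ such that $Du=0$ on $\A$ and $u(\A)$ contains a nondegenerate interval.
\end{The}

\begin{proof}
Put $\theta(\ba)=\Theta(o(\ba))$. Let $\ba$ and $\ba'$ be codes of the same point $x$. By Lemma \ref{lem:orbits}, for each $j$ there is an orbit $o_j$ with state $\xi_\infty(x)$ at time $0$ and instructions
\[
\be^-(\ba)\,.\,\m_1W_1(\ba)\cdots W_j(\ba)\,W_{j+1}(\ba')W_{j+2}(\ba')\cdots.
\]
Its shifts to the beginning of $W_i(\ba')$ converge to $o(\ba')$ as $i\to\infty$. So $\theta(\ba')$ is an $\omega$-limit point of $\Theta(o_j)$, and $h(\Theta(o_j),\theta(\ba'))=0$. Since $o_j\to o(\ba)$, we get
\begin{equation}\label{eq:same}
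h(\theta(\ba),\theta(\ba'))=0\qquad\text{whenever }x(\ba)=x(\ba').
\end{equation}
Thus $\theta(\ba)\in\A$, and its static class depends only on $x(\ba)$. The map $\ba\mapsto\theta(\ba)$ is continuous, and $\ba\mapsto x(\ba)$ is a quotient map. We obtain a continuous map $\iota:K\to\A_M$.

For arbitrary codes, Propositions \ref{pro:realize}(2) and \ref{pro:drift} give a constant $c>0$ such that
\begin{equation}\label{eq:lower}
h(\theta(\ba),\theta(\ba'))\ge c\,\bigl|s(x(\ba))-s(x(\ba'))\bigr|^{12/5}.
\end{equation}
Hence $\iota$ is injective, and so it is an embedding of the cube $K$.

Fix $\ba$ and let $u=h(\theta(\ba),\cdot)$. This is a weak KAM solution with $Du=0$ on $\A$. Since $h\ge0$, the triangle inequality gives $|u(\theta)-u(\theta')|\le\delta(\theta,\theta')$. So $u$ induces a continuous function on $\A_M$. It vanishes at $\iota(x(\ba))$, and by \eqref{eq:lower} it is positive on the rest of the connected set $\iota(K)$.
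\end{proof}

\begin{Cor}\label{cor:universal}
The conditions {\rm(a)}, {\rm(b)} and {\rm(c)} in Main Result 1 are equivalent.
\end{Cor}

\begin{proof}
A finite-dimensional compact metric space embeds in some cube \cite{HW}. So (a) implies (c) by Theorem \ref{thm:main}, and (c) clearly implies (b). By Proposition \ref{pro:basic}(5), the Hausdorff dimension of $\A_M$ is at most $\frac12\dim M$. It bounds the topological dimension \cite{HW}, so (b) implies (a).
\end{proof}

\subsection{Riemannian case}\label{sec:riem}

\begin{Cor}\label{cor:riem}
Let $X$ be the field of Theorem \ref{thm:main} on $\T^n$. For $\varepsilon>0$, consider the polynomial metric
\[
g=d\vartheta^2+|d\theta-\varepsilon X(\theta)\,d\vartheta|^2
\]
on $\T\times\T^n$. The Mather quotient of $L=\frac12g(v,v)-d\vartheta(v)$ is bi-Lipschitz equivalent to that of $L_X$. In particular, it contains a copy of $[0,1]^r$.
\end{Cor}

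\begin{proof}
We have
\[
L+\tfrac12=\tfrac12(\dot\vartheta-1)^2+\tfrac12|\dot\theta-\varepsilon X\dot\vartheta|^2.
\]
This lies between two positive multiples of $\frac12(\dot\vartheta-1)^2+L_{\varepsilon X}$, and $c[L]=1/2$. In time $T$, the coordinate $\vartheta$ can join any two points of $\T$ at a cost $O(1/T)$. So the barrier of $L$ between $(\vartheta,\theta)$ and $(\vartheta',\theta')$ lies between two positive multiples of the barrier of $L_{\varepsilon X}$ between $\theta$ and $\theta'$. By rescaling time, the latter equals $\varepsilon h(\theta,\theta')$, where $h$ is the barrier of $L_X$.
\end{proof}

\subsection{Chain recurrence and semicontinuity}\label{sec:chain}

Take $r=1$. Let $x^0,x^1$ be the endpoints of the arc $K$, with $s(x^i)=i$, and let $\ba^0,\ba^1$ be codes for them. We add two instructions to the system of Subsection \ref{sec:discrete}.
\begin{enumerate}[--]
\item The instruction $\mathsf j$ translates both $x$ and $y$ by $x^0-x^1$ and leaves the stack vectors unchanged. Its domains are $P_{\mathsf j}=\{\xi_\infty(x^1)\}$ and $P'_{\mathsf j}=\{|s(x)-1|<1/4\}$.
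\item The instruction $\m_1'$ has the same domains as $\m_1$. It applies $\m_1$ and then translates the state by $\tau v$, where $v=8^i(\xi_i(x)-\xi_{i+1}(x))$. This vector depends neither on $i$ nor on $x$.
\end{enumerate}
Let $X_\tau$ and $\Theta_\tau$ be given by Proposition \ref{pro:realize}. Let $o_*$ be the orbit with instructions $\be^-(\ba^1)\,.\,\mathsf j\,\be^+(\ba^0)$ and state $\xi_\infty(x^1)$ at time $0$. It is an orbit for every $\tau$.

\begin{The}\label{thm:chain}
The point $\Theta_0(o_*)$ is chain recurrent for $X_0$ and does not belong to $\A(L_{X_0})$. For $\tau=8^{-i}$ with $i$ large, $\Theta_\tau(o_*)$ belongs to $\A(L_{X_\tau})$. These points converge to $\Theta_0(o_*)$ as $i\to\infty$.
\end{The}

\begin{proof}
Write $\theta(\ba)=\Theta_\tau(o(\ba))$. The proof of \eqref{eq:same} is valid for every $\tau$, so these points lie in the Aubry set.

We shall use the following consequence of Proposition \ref{pro:basic}(2),(3). Suppose that an orbit $o$ agrees, up to shifts, with $o'$ in the far past and with $o''$ in the far future. Then $\Theta_\tau(o)$ shares an $\alpha$-limit point with $\Theta_\tau(o')$ and an $\omega$-limit point with $\Theta_\tau(o'')$. If these last two points lie in the Aubry set, it follows that
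\begin{equation}\label{eq:glue}
h(\Theta_\tau(o'),\Theta_\tau(o))=h(\Theta_\tau(o),\Theta_\tau(o''))=0.
\end{equation}
In particular, for every $\tau$,
\begin{equation}\label{eq:hetero}
h(\theta(\ba^1),\Theta_\tau(o_*))=h(\Theta_\tau(o_*),\theta(\ba^0))=0.
\end{equation}

\emph{The case $\tau=0$.}
By Conley's theorem \cite{Conley}, there is a continuous function that is constant on each chain class, separates these classes, and maps the chain recurrent set onto a nowhere dense subset of $\R$. By \eqref{eq:same} and Proposition \ref{pro:basic}(4), its value at $\theta(\ba)$ is a continuous function of $x(\ba)\in K$. Since $K$ is connected, this value is constant. So $\theta(\ba^0)$ and $\theta(\ba^1)$ are in the same chain class. By \eqref{eq:hetero}, $\Theta_0(o_*)$ is chain recurrent.

Suppose that $\Theta_0(o_*)\in\A$. Proposition \ref{pro:realize}(2) then gives pseudo-orbits of arbitrarily small cost that start with $\mathsf j$ and go from $\xi_\infty(x^1)$ back to $\xi_\infty(x^1)$. Consider the segment from time $1$ to the next use of $\mathsf j$, or to the end if there is none. As $\m_1'$ acts like $\m_1$ when $\tau=0$, this is a pseudo-orbit of the original system. Along it, $s(x)$ goes from nearly $0$ to more than $3/4$. This contradicts Proposition \ref{pro:drift}.

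\emph{The case $\tau=8^{-i}$.}
Put $U(\ba)=C_i(\ba)\m_1'$. By Lemma \ref{lem:orbits}(1) and the choice of $v$, the sequence $U(\ba)$ leads from $\xi_i(x)$ to itself whenever $|x-x(\ba)|\le\lambda^{\kappa i}/4$. This gives periodic orbits. Let $\theta(\ba,x)\in\A$ be their images under $\Theta_\tau$.

For fixed $\ba$, Propositions \ref{pro:realize}(3) and \ref{pro:basic}(5) give
\[
\delta(\theta(\ba,x),\theta(\ba,x'))\le C|x-x'|^2.
\]
Subdividing the segment $[x,x']$ shows that this distance is zero. For fixed $x$ and two admissible codes, apply \eqref{eq:glue} to the orbit
\[
\cdots U(\ba)U(\ba)U(\ba')U(\ba')\cdots
\]
and to the one with the codes exchanged. This gives $\delta(\theta(\ba,x),\theta(\ba',x))=0$. Since $K$ is connected, all the points $\theta(\ba,x)$ lie in one static class.

Finally, apply \eqref{eq:glue} to the two orbits
\begin{gather*}
\be^-(\ba^0)\,\m_1W_1(\ba^0)\cdots W_{i-1}(\ba^0)\,U(\ba^0)U(\ba^0)\cdots,\\
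\cdots U(\ba^1)U(\ba^1)\,W_i(\ba^1)W_{i+1}(\ba^1)\cdots.
\end{gather*}
The first joins $\theta(\ba^0)$ to that class at zero cost, and the second joins that class to $\theta(\ba^1)$. Hence $h(\theta(\ba^0),\theta(\ba^1))=0$. Together with \eqref{eq:hetero}, this shows that $\Theta_\tau(o_*)\in\A(L_{X_\tau})$. The convergence is the last assertion of Proposition \ref{pro:realize}.
\end{proof}

\end{document}
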